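# Density of SO(3)-Witten–Reshetikhin–Turaev quantum representations at all odd levels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the closure of the image of every SO(3) quantum representation of a pure mapping class group, for all odd levels $p\ge5$, all genera and all colorings. The image is dense in the projective unitary group, except for the closed torus and for an icosahedral family on the four-holed sphere at levels divisible by $15$. This extends the density theorem of Detcherry, Godfard and Santharoubane, which requires a prime level and, in genus at most $2$, conditions on the genus and the colors. The proof uses Hodge structures on a well-chosen Galois conjugate, together with Dotsenko–Fateev integrals.

## 1. Introduction

### 1.1. Images of quantum representations

Let $\Sigma_{g,n}$ be an oriented surface of genus $g$ with $n$ punctures, let $p\ge5$ be odd, and put $\Lambda=\{0,2,\dots,p-3\}$. To a coloring $\underline\lambda\in\Lambda^n$, the SO(3) TQFT of [BHMV] attaches a projective representation $\rho_{p,g,\underline\lambda}$ of $\mathrm{PMod}(\Sigma_{g,n})$ on a space $V_{p,g,\underline\lambda}$. It is defined over $\mathbb Q(\zeta_p)$ and is unitary for a suitable complex embedding.

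Freedman, Larsen and Wang [FLW] proved density for $p=5$ and for the Jones representations of braid groups. Braids with all strands colored by $2$ are treated in [LRW]. For $p$ prime, Larsen and Wang [LW] proved density for closed surfaces of genus at least $2$, and Funar and Lochak [FL] added a once-punctured case. The strongest result so far is due to Detcherry, Godfard and Santharoubane [DGS, Theorems 1.2 and 5.1]. It gives density for $p$ prime, $g\ge3$ and all colorings, and for many colorings in genus $1$ and $2$.

At a prime level, the eigenvalue of a Dehn twist determines the color of its curve. This fails at composite levels, where even irreducibility seems to have been known only in special cases; see [Ro, Ko1, KS]. Some criteria for the image to be infinite are given in [Ko2, EF].

### 1.2. The density theorem

**Theorem 1.1.** *Let $p\ge5$ be odd, let $g,n\ge0$, and let $\underline\lambda\in\Lambda^n$ satisfy $V_{p,g,\underline\lambda}\neq0$. Then $\rho_{p,g,\underline\lambda}$ has dense image in $\mathrm{PSU}(V_{p,g,\underline\lambda})$, except in the following two cases, where the image is finite.*

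*(a) $g=1$ and all colors are $0$.*

*(b) $g=0$, $15$ divides $p$, exactly four colors are non-zero, and the four corresponding integers $\lambda_i+1$ are, up to order and signs modulo $p$, one of*
$$\Big(2,\ \frac p5,\ \frac p3,\ \frac{2p}5\Big),\qquad \Big(1+\frac p{15},\ 1+\frac{2p}{15},\ 1+\frac{4p}{15},\ 1+\frac{8p}{15}\Big).$$
*In this case the dimension is $2$ and the image is $A_5$.*

In particular, at a prime level the closed torus is the only exception.

The method differs from that of [DGS], which goes through tensor-indecomposability and weight-multiplicity-free representations. We start from four-holed spheres and one-holed tori. By a theorem of Godfard [Go], every Galois conjugate carries a variation of Hodge structure. We square the root of unity repeatedly, until the representation first fails to be unitary. At that point, in dimension at least $4$, all Hodge numbers but at most one are equal to $1$.

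Irreducibility then comes from a degree estimate for Wronskians of Dotsenko–Fateev integrals [DF], and the Hodge grading forces the monodromy to be as large as possible. The relation between these integrals and $q$-Racah polynomials is due to Mimachi [Mi], and their generic monodromy is discussed in [FR]. Hodge-theoretic proofs of big monodromy are a known theme (see for instance [LLS]), and Hodge structures of quantum representations at level $5$ are studied in [DeM].

Larger surfaces are reached by an induction with Goursat's lemma, in the spirit of [FLW] and of the work of Kuperberg and Ming [KM] at generic parameter.

### 1.3. Applications

It follows from Theorem 1.1 that, apart from case (a), all SO(3) quantum representations are irreducible at every odd level. We also obtain the following two results.

**Corollary 1.2.** *Let $p\ge7$ be odd, $g\ge2$ and $\underline\lambda\in\Lambda^n$. For all but finitely many maximal ideals $J\subset\mathbb Z[\zeta_p]$, the image of $\rho_{p,g,\underline\lambda}$ modulo $J$ contains the group $\mathrm{PSL}$ over $\mathbb Z[\zeta_p]/J$ if $\overline J\ne J$, and the group $\mathrm{PSU}$ if $\overline J=J$.*

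This corollary is not effective. We do not extend [DGS, Theorem 1.3], which treats every unramified $J$, beyond its range of $p$ prime and $g\geq3$.

**Corollary 1.3.** *The groups $\mathrm{PMod}(\Sigma_{1,2})$, $\mathrm{PMod}(\Sigma_{1,3})$ and $\mathrm{PMod}(\Sigma_{2,1})$, which are left out of [DGS, Theorem 9.2], are residually finite simple.*

### 1.4. Organization of the paper

Section 2 contains preliminaries. For four-holed spheres and one-holed tori, Section 3 computes Hodge numbers, Section 4 constructs the integral model, and Section 5 proves Theorem 1.1. The induction is carried out in Section 6, and the corollaries are proved in Section 7.

## 2. Preliminaries

### 2.1. Labels, bases and curve operators

Put $m=(p-1)/2$. The *label* of a color $\lambda$ is the class of $\lambda+1$ in $(\mathbb Z/p\setminus\{0\})/\pm1$. We represent labels by integers in $[1,p-1]$. Each label has one odd representative, and one *reduced* representative, in $[1,m]$. Punctures with the trivial label $1$ can be erased, and from now on $n$ counts the others. We write $V(g;a_1,\dots,a_n)$ for the TQFT space with given labels.

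Three labels are *admissible* if, for representatives $x,y,z$ with odd sum,
$$|x-y|<z<\min(x+y,\,2p-x-y).$$
A pants decomposition gives a basis of $V$, indexed by the admissible labelings of the dual graph. The triple $(m,m,z)$ is always admissible, so $V\ne0$ when $g\ge1$. The restriction of $V$ to a subsurface is a direct sum of TQFT spaces of that subsurface, which we call *pieces*.

Let $q=e^{i\pi t/p}$, with $t$ even and prime to $p$. Different values of $t$ give Galois conjugate representations, one of which is unitary. We set
$$\mathsf S(x)=2\sin\pi x,\qquad \mathsf C(x)=2\cos\pi x,\qquad \langle k\rangle=\mathsf S(kt/p),\qquad w(k)=\mathsf C(kt/p).$$
On a basis vector with label $x$ along a curve $\delta$, the Dehn twist $T_\delta$ acts by $\theta_x=q^{(x^2-1)/2}$, the exponent being computed in $\mathbb Z/p$. The negative $W_\delta$ of the curve operator acts by $w(x)$. Since $p$ is odd, $w(x)\neq0$ and $w(x)^2$ determines the label $x$.

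We call $V$ *dense* if the image is Zariski dense in $\mathrm{PGL}(V)$. This does not depend on $t$, and it is equivalent to density in $\mathrm{PSU}(V)$ for the unitary conjugate. For the closed torus, the image is finite [Gi].

We use two facts about a semisimple Lie algebra $\mathfrak g\subset\mathfrak{sl}(V)$ acting irreducibly.

* **(L1)** If $\mathfrak g$ contains a nilpotent of rank one, it is $\mathfrak{sl}(V)$ or $\mathfrak{sp}(V)$ [Ka2, Theorem 1.4].
* **(L2)** If $\mathfrak g$ contains a nilpotent with a single Jordan block, it is $\mathfrak{sl}(V)$ or it preserves a non-degenerate bilinear form [Ka1, Theorem 11.6].

### 2.2. Four-holed spheres and one-holed tori

A *Leonard pair* is a pair $(X,Y)$ of diagonalizable operators, each of which is tridiagonal, with non-zero entries next to the diagonal, in an ordered eigenbasis of the other. Such a pair acts irreducibly. It is determined up to isomorphism by its two ordered spectra and by the diagonal entry of $Y$ at an extreme eigenvector of $X$. Indeed, this entry determines the parameter $\varphi_1$ of [Te, Theorem 1.9], and parts (iii) and (iv) of that theorem give all the other parameters.

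On a four-holed sphere, let $\delta_1,\delta_2,\delta_3$ be the curves of a lantern relation, with operators $T_i$ and $W_i$. On a one-holed torus, let $\delta_1,\delta_2$ be curves meeting once. In both cases $T_1$ and $T_2$ generate the image. The standard fusion formulas show that any two of the $W_i$ form a Leonard pair (see [MP]). We always write $\dim V=N+1$.

On the torus, let $2c+1$ be the odd representative of the boundary label. The basis is indexed by the reduced labels $c+1,\dots,m$. If $N\geq1$, the diagonal entry of $W_2$ at the label $c+1$ is $0$.

On the sphere, suppose that $\delta_i$ separates the labels $a,b$ from $c,d$, and put $\pi_i=w(a)w(b)+w(c)w(d)$.

**Lemma 2.1.** *For a four-holed sphere with $N\ge1$, there are positive integers $s_0,\dots,s_3$ with $\sum s_i+2(N-1)=p$ for which the following hold, where $\{i,j,k\}=\{1,2,3\}$ and $b_i=s_j+s_k+N-1$.*

1. *The labels on $\delta_i$ are $b_i-N,b_i-N+2,\dots,b_i+N$, and $\pi_i=w(N+1)w(b_i)+w(b_j)w(b_k)$.*
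2. *The boundary labels are $(N+1,b_1,b_2,b_3)$ or $(s_0+N,\dots,s_3+N)$, up to order.*
3. *If $s_2+s_3\ne2$, the diagonal entry of $W_2$ at the label $b_1-N$ on $\delta_1$ is*
$$w(b_2+N)+\frac{\langle s_1+N-1\rangle\langle s_2\rangle\langle N\rangle}{\langle s_2+s_3\rangle}.\tag{2.1}$$

Permuting the $s_i$ by the Klein four-group replaces each $b_i$ by $b_i$ or $p-b_i$, so these statements remain true.

*Proof.* Take reduced representatives and, if their sum is odd, replace the largest one $x$ by $p-x$. We obtain $a\le b\le c\le d$ with even sum $2\tau\le2p$.

For each way of pairing the four labels, the range of labels on the separating curve and the constant $\pi_i$ depend only on the two sums and the two absolute differences, taken as unordered pairs. These are preserved by the Regge symmetry $x\mapsto\tau-x$. Applying it if necessary, we may assume $a+d\le b+c$.

The three ranges then have $a$ elements and centers $b,c,d$. So $a=N+1$, and we let $b_i$ be the label paired with $a$ by $\delta_i$. The numbers
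$$s_i=\tfrac12(b_j+b_k-b_i-N+1),\qquad s_0=p-\tfrac12(b_1+b_2+b_3+N-1)$$
are positive integers. The Regge transform of $(N+1,b_1,b_2,b_3)$ is $(p-s_0-N,s_1+N,s_2+N,s_3+N)$. This proves (1) and (2).

The skein relations of [BP] read
$$\frac{qW_1W_2-q^{-1}W_2W_1}{q-q^{-1}}+w(1)W_3=\pi_3,$$
together with their cyclic permutations. Taking diagonal entries at the label $x$ on $\delta_1$, we see that the entry $u$ of $W_2$ satisfies
$$(w(x)^2-w(1)^2)\,u=w(x)\pi_3-w(1)\pi_2.$$
For $x=A-1$ with $A=s_2+s_3$, this becomes
$$\langle A\rangle\langle A-2\rangle u=\langle A-2\rangle\big(\langle A+N\rangle w(b_2)-\langle N\rangle w(b_3)\big).$$
Formula (2.1) now follows from the identities
$$\langle A+N\rangle w(b_2)-\langle A\rangle w(b_2+N)=\langle N\rangle w(A-b_2),\qquad w(A-b_2)-w(b_3)=\langle s_1+N-1\rangle\langle s_2\rangle.\qquad\square$$

## 3. Hodge numbers

In Sections 3 to 5, the surface is a four-holed sphere or a one-holed torus. We view $V$ as a local system on $\mathcal M=\mathbb P^1\setminus\{0,1,\infty\}$, which is $\mathcal M_{0,4}$ or the modular curve $Y(2)$ respectively. The counterclockwise monodromies at $0$ and $1$ are $T_1,T_2$ for the sphere and $T_1^2,T_2^2$ for the torus; the opposite convention only replaces $q$ by $q^{-1}$.

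We use linear lifts with local monodromies of finite order. They extend over the cusps on a finite Galois cover $\overline{\mathcal M}\to\mathbb P^1$, for instance a Fermat curve.

### 3.1. Hodge structures on conformal blocks

Godfard proved that the flat bundles of any modular functor carry polarized complex variations of Hodge structure (VHS), compatible with the gluing and permutation isomorphisms [Go]. We work on the dual $V^*$, and we grade it by *depth*: the smallest step of the Hodge filtration has depth $0$, and the Higgs field $\vartheta$ raises depth by one. Sharing the contribution of each edge between its two ends, Godfard's theorem gives the following.

**Theorem 3.1** (Godfard). *For each $t$ there is a symmetric function $h$ on admissible triples with the following property. At the cusp of a pants decomposition, each dual basis vector is homogeneous, and its depth is the sum of $h$ over the vertices, up to a constant independent of the vector.*

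We also use the following standard facts [De, Si].

* **(H1)** A VHS is a direct sum of sub-VHS that are irreducible as local systems. An irreducible local system carries at most one VHS, up to shift.
* **(H2)** On a compact curve, a $\vartheta$-stable subbundle of the graded bundle has degree at most $0$.
* **(H3)** The Lie algebra of the Zariski closure of the monodromy is a sub-VHS of the endomorphism bundle, and it contains the values of $\vartheta$ and of its adjoint.

Generating functions for the Hodge numbers are computed in [Go] and [BFM]. We need the depth of each basis vector, so we compute $h$ directly. Put $\psi(k)=\lfloor kt/p\rfloor$.

**Lemma 3.2.** *If both triples $(y\pm1,c,d)$ are admissible, then $h(y+1,c,d)-h(y-1,c,d)$ equals*
$$\Delta(y;c,d)=\tfrac12\psi(y-1)+\psi(y)+\tfrac12\psi(y+1)-\psi\big(\tfrac{y+c+d}2\big)-\psi\big(\tfrac{y+c-d}2\big)-\psi\big(\tfrac{y-c+d}2\big)+\psi\big(\tfrac{c+d-y}2\big).$$

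*Proof.* The space $V(0;2,y,c,d)$ has $N=1$, with
$$s_0=p-\tfrac{y+c+d}2,\qquad s_1=\tfrac{c+d-y}2,\qquad s_2,s_3=\tfrac{y\pm(c-d)}2.$$
It is irreducible, because each $T_i$ has distinct eigenvalues and so $W_i$ is a polynomial in $T_i$. Let $\alpha_i$ be the fractional part of $ts_i/p$.

An irreducible local system of rank two on $\mathcal M$ is determined by its local monodromies. Hence, up to a twist of rank one, $V$ is the space of Euler integrals
$$\int u^{\alpha_1-1}(u-z)^{\alpha_0-1}(u-1)^{\alpha_2-1}\,du.$$
By [DM, §2], its VHS is pure if $\sum\alpha_i$ is $1$ or $3$. If the sum is $2$, the Hodge numbers are $(1,1)$, and the line of depth $0$ is spanned by the integrand. At $z=0$, this line tends to the eigenline with the smaller exponent. The exponents are $0$ for the label $y+1$ and $\alpha_0+\alpha_1-1$ for the label $y-1$.

In all cases, the depth of $y+1$ minus the depth of $y-1$ is therefore $\lfloor\alpha_2+\alpha_3\rfloor-\lfloor\alpha_0+\alpha_1\rfloor$. Using $\psi(p-k)=t-1-\psi(k)$, one finds that this equals $\Delta(y;c,d)+\Delta(y;2,y)$. By Theorem 3.1, it is also the sum of the increments of $h$ for $(c,d)$ and for $(2,y)$. Taking $(c,d)=(2,y)$ first, and then a general pair, gives the lemma. $\square$

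### 3.2. The critical Galois conjugate

A *system of weights* consists of numbers $\gamma,\alpha_0,\dots,\alpha_3\in(0,1)$ with
$$\alpha_0+\alpha_1+\alpha_2+\alpha_3+2(N-1)\gamma=2,$$
such that none of the following numbers is an integer:

* $k\gamma$, for $1\le k\le N$;
* $\alpha_i+k\gamma$, for $0\le k<N$;
* $\alpha_i+\alpha_j+k\gamma$, for $i\ne j$ and $0\le k\le2N-2$.

Its *exponents* at the $i$-th cusp, for $i=1,2,3$, are the $N+1$ distinct real numbers
$$e_j=e^{(i)}_j=j(\alpha_0+\alpha_i-1)+j(j-1)\gamma\qquad(0\le j\le N).$$
Let $r(j)$ be the number of exponents smaller than $e_j$. Let $\nu$ be the number of integers $k\in[0,N-1]$ with $\alpha_0+k\gamma<1$.

Consider a sphere with $N\ge2$. For $t=1,2,4,\dots$, let $\gamma=t/p$, let $\alpha_i$ be the fractional part of $ts_i/p$, and put $\kappa(t)=\sum\alpha_i+2(N-1)\gamma$. We have $\kappa(1)=1$. If $\kappa(t)=1$, then at most one $\alpha_i$ exceeds $\frac12$, so $\kappa(2t)\in\{1,2\}$.

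Since $\gamma$ is unbounded, there is a first power of two with $\kappa(t)=2$. We call it *critical*. It gives a system of weights, and we use the Klein four-group to make $\alpha_0$ the largest weight.

We number the basis at $\delta_i$ so that the $j$-th vector has label $s_0+s_i+2j-1$. Up to a common scalar, $T_i$ acts on this vector by $e^{2\pi\sqrt{-1}\,e_j}$.

**Proposition 3.3.** *If $t\geq 2$ and $\kappa(t)=1$, the VHS is pure. For the critical $t$, the $j$-th vector has depth $\min(r(j),\nu)-\epsilon(j)$, where $\epsilon(j)=1$ if $N\gamma>1$ and $r(j)\ge N-1$, and $\epsilon(j)=0$ otherwise. The Hodge numbers, in order of increasing depth, are:*

* **(A)** *$(1^{N+1})$, if $\nu=N$ and $N\gamma<1$;*
* **(B)** *$(1^{N-2},2,1)$, if $\nu=N$ and $N\gamma>1$;*
* **(C)** *$(1^\ell,N+1-\ell)$ with $\ell=\nu-\lfloor N\gamma\rfloor$, if $\nu<N$.*

*The first Hodge number is $1$ if $N\ge3$ or $N\gamma<1$.*

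*Proof.* The sum $\Delta(y;a,b)+\Delta(y;c,d)$ is invariant under the Regge symmetry. So we may take the boundary labels to be $(N+1,b_1,b_2,b_3)$. Let $d(j)$ be the depth of the vector with label $s_2+s_3+2j-1$ on $\delta_1$. Put
$$f_k=\lfloor\alpha_2+\alpha_3+k\gamma\rfloor,\qquad g_{uv}(k)=\lfloor\alpha_u+k\gamma\rfloor+\lfloor\alpha_v+k\gamma\rfloor+\lfloor(k+1)\gamma\rfloor.$$
Lemma 3.2 with $y=s_2+s_3+2j$, together with $\sum\psi(s_i)=t-\kappa$, gives
$$d(j+1)-d(j)=\big[f_{2j-1}+2f_{2j}+f_{2j+1}-f_{j-1}-f_{N+j}+1-\kappa\big]-g_{23}(j)+g_{01}(N-1-j).\tag{3.1}$$
The terms $f_{-1}$ and $f_{2N-1}$ cancel when they occur. If $\kappa=1$, all remaining terms vanish.

Let $\kappa=2$, and form the exponents with the pair $(\alpha_2,\alpha_3)$. For $j<j'$, we have $e_j<e_{j'}$ exactly when $f_{j+j'-1}=1$. Hence
$$r(j)=\sum_{k=j-1}^{2j-2}f_k+\sum_{k=2j}^{N+j-1}(1-f_k),$$
and the bracket in (3.1) is $r(j+1)-r(j)$.

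Exchanging the two pairs of weights, and $j$ with $N-j$, translates the exponents by a constant. So the resulting formula for the depth is symmetric, and we may use the pair $(\alpha_0,\alpha_i)$ with $\alpha_0$ largest. As $\kappa=2$, the only floors in the $g_{uv}$ that can be non-zero are $\lfloor\alpha_0+k\gamma\rfloor$ and $\lfloor N\gamma\rfloor$. Up to a constant, the depth is then
$$r(j)-\max(j-\nu,0)-\lfloor N\gamma\rfloor\,\mathbf 1_{j\in\{0,N\}}.$$

If $\nu<N$, then $\alpha_0+\nu\gamma>1$, so $r(j)=j$ for $j>\nu$. The first two terms therefore equal $\min(r(j),\nu)$ in all cases.

If $N\gamma>1$, then $\kappa=2$ gives
$$\alpha_0+\alpha_i+(N-2)\gamma<1<\alpha_0+\alpha_i+N\gamma.\tag{3.2}$$
Thus $\nu\ge N-1$, and $e_0,e_N$ are the two largest exponents. The proposition follows. $\square$

**Lemma 3.4.** *Let $E_0<\dots<E_N$ be the exponents at one cusp.*

1. *We have $E_{k+1}-E_k<1$. In types (A) and (B), if the depth of $j'$ exceeds that of $j$ by one, then $0<e_{j'}-e_j<1$.*
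2. *If $N\ge3$, then $E_N-E_{N-2}>E_2-E_0$.*
3. *Given $N$ and $\gamma$, the set of exponents up to translation determines $|\beta|$, where $\beta=\alpha_0+\alpha_i-1+(N-1)\gamma$.*

*Proof.* Up to a constant, $e_j=\gamma(j-j_*)^2$ with $j_*=N/2-\beta/(2\gamma)$. Moreover $|e_{j+1}-e_j|=|\alpha_0+\alpha_i+2j\gamma-1|<1$, so $E_{k+1}-E_k<1$.

In type (B), (3.2) gives $|j_*-N/2|<\frac12$. The sorted exponents then alternate between the two sides of $j_*$, so $E_{k+2}-E_k$ is some $|e_{j+1}-e_j|$. This proves (1).

Let $d_0<\dots<d_N$ be the distances $|j-j_*|$. Their successive differences alternate between two numbers with sum $1$ until one side of $j_*$ is exhausted, and equal $1$ afterwards. So $d_{k+2}-d_k$ is non-decreasing, while $d_{k+2}+d_k$ is increasing. This proves (2).

Finally, the variance of the $e_j$ is an increasing function of $\beta^2$, which proves (3). $\square$

**Proposition 3.5.** *Consider a torus with $c,N\ge1$, and take $t=2$. The vector with label $m-j$ has depth $\min(j,c)$. The Hodge numbers are of type (A) or (C), as listed in Proposition 3.3, for the system of weights*
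$$\gamma=\frac1p,\qquad \alpha_0=1-\frac{2c-1}{2p},\qquad \alpha_1=\alpha_2=\alpha_3=\frac{2c+3}{2p}.$$

*Proof.* Put $z=2c+1$ and $F(k)=\psi(1)+\dots+\psi(k)=\max(k-m,0)$. For odd $x$, the depth increases from $x$ to $x+2$ by $\Delta(x+1;x,z)+\Delta(x+1;x+2,z)$. Up to a constant, it is therefore
$$F(x)+F(x-1)-F(x+c)-F(x-c-1).$$
This equals $\min(j,c)-c$, both for $x=m-j$ and for $x=p-(m-j)$. Since $N=m-c-1$, the displayed numbers form a system of weights, with $e_j=j(j+1)/p$, $\nu=\min(c,N)$ and $N\gamma<1$. $\square$

## 4. Dotsenko–Fateev integrals

The aim of this section is Proposition 4.3, which gives irreducibility in type (C). In that type, the Hodge grading and the Dehn twists need not separate the basis vectors.

### 4.1. The integral model

Fix a system of weights and $z\in(0,1)$. For $a+b+c+d=N$, set
$$[a,b,c,d]=(a)!\,(b)!\,(c)!\,(d)!\int\prod_k|u_k|^{\alpha_1-1}|u_k-z|^{\alpha_0-1}|u_k-1|^{\alpha_2-1}\prod_{k<l}|u_k-u_l|^{2\gamma}\,du.$$
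Here $(a)!=\prod_{k=1}^a\mathsf S(k\gamma)$. The integral is over $u_1<\dots<u_N$, with $a,b,c,d$ variables in $(0,z)$, $(z,1)$, $(1,\infty)$ and $(-\infty,0)$ respectively. It converges, because the integrand is $O(|u_k|^{-1-\alpha_3})$ at infinity. Put
$$I_j=[j,0,N-j,0],\qquad J_j=[0,j,0,N-j].$$

**Proposition 4.1.** *The $I_j$ and the $J_j$ are two bases of one space $\mathcal S$, which continues to a local system on $\mathcal M$. At $0$, $1$ and $\infty$, it has bases whose elements are a power of the local coordinate times a holomorphic unit. The powers are*
$$e_j^{(1)}\ \ (\text{for }I_j),\qquad e_j^{(2)}\ \ (\text{for }J_j),\qquad N(1-\alpha_0)+e^{(3)}_j.$$
*Define operators by $XI_j=x_jI_j$ and $YJ_j=y_jJ_j$, where*
$$x_j=\mathsf C(\alpha_0+\alpha_1+(2j-1)\gamma),\qquad y_j=\mathsf C(\alpha_0+\alpha_2+(2j-1)\gamma).$$
*Then $(X,Y)$ is a Leonard pair, and the diagonal entry of $Y$ at $I_N$ is*
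$$\mathsf C(\alpha_0+\alpha_2-\gamma)+\frac{\mathsf S(\alpha_1+(N-1)\gamma)\,\mathsf S(\alpha_2)\,\mathsf S(N\gamma)}{\mathsf S(\alpha_2+\alpha_3)}.\tag{4.1}$$

*Proof.* Fix $N-1$ variables, with $a,b,c$ of them in the first three intervals, and apply Cauchy's theorem to the last variable in the upper half-plane. The argument of the integrand jumps by $2\pi\gamma$ at each fixed variable, and by $\pi(\alpha_i-1)$ at each finite puncture.

In an interval containing $a$ fixed variables, the $a+1$ phases add up to their central phase times $\mathsf S((a+1)\gamma)/\mathsf S(\gamma)$. This factor is absorbed by the factorials. Dividing by the phase of the fourth interval and taking imaginary parts, we get
$$\mathsf S(\alpha_0+\alpha_1+(2a+b)\gamma)\,[a,b+1,c,0]=\mathsf S(\alpha_1+a\gamma)\,[a+1,b,c,0]-\mathsf S(\alpha_3+c\gamma)\,[a,b,c+1,0].\tag{4.2}$$
The same argument gives the relations obtained from the dihedral symmetries of the four intervals. All their coefficients are non-zero. Hence the six families of integrals supported on two given intervals all span the same space $\mathcal S$.

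Substituting $u=zv$ for the variables in $(0,z)$ shows that $z^{-e^{(1)}_j}I_j$ is holomorphic on $\mathbb C\setminus[1,\infty)$ and non-zero at $0$. The $J_j$ behave in the same way at $1$. So $\dim\mathcal S=N+1$, and $\mathcal S$ continues to a local system. For $z<0$, it is spanned by the analogous integrals for the new order of the punctures. Those with $j$ variables in $(-\infty,z)$ and $N-j$ in $(0,1)$ give the stated basis at $\infty$, by the same substitution.

We claim that
$$X[a,b,c,0]=x_a[a,b,c,0]-\mathsf S(\alpha_1+a\gamma)\,\mathsf S(b\gamma)\,[a+1,b-1,c,0].$$
This holds for $b=0$. To pass from $b$ to $b+1$, apply $X-x_a$ to (4.2), and use (4.2) for $(a+1,b-1,c)$. With $v=\alpha_0+\alpha_1+2a\gamma$, the claim reduces to the identity
$$\mathsf S(v)\mathsf S(\gamma)+\mathsf S(b\gamma)\mathsf S(v+(b+1)\gamma)=\mathsf S((b+1)\gamma)\mathsf S(v+b\gamma).$$

In the basis $v_a=[a,N-a,0,0]$, the claim and its mirror image read
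$$Xv_a=x_av_a-\mathsf S(\alpha_1+a\gamma)\mathsf S((N-a)\gamma)\,v_{a+1},\qquad Yv_a=y_{N-a}v_a-\mathsf S(\alpha_2+(N-a)\gamma)\mathsf S(a\gamma)\,v_{a-1}.$$
So, for $j\geq 1$, $X$ maps the span of the $J_k$ with $k\ge j$ into the span of those with $k\ge j-1$, but not into itself. The basis $[a,0,0,N-a]$ gives the same statement for the reverse order of the $J_k$. Thus $X$ is tridiagonal in the basis $(J_k)$, with non-zero entries next to the diagonal. By symmetry, $(X,Y)$ is a Leonard pair.

Finally $v_N=I_N$, and the component of $v_{N-1}$ along this eigenvector of $X$ is
$$-\frac{\mathsf S(\alpha_1+(N-1)\gamma)\,\mathsf S(\gamma)}{x_N-x_{N-1}},\qquad\text{with}\quad x_N-x_{N-1}=\mathsf S(\alpha_2+\alpha_3)\mathsf S(\gamma).$$
This gives (4.1). $\square$

**Proposition 4.2.** *For a sphere at the critical $t$, and for a torus as in Proposition 3.5, $V$ is isomorphic to $\mathcal S$ up to a twist of rank one.*

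*Proof.* For the sphere, put $\varepsilon_i=(-1)^{\psi(s_i)}$. Since $\sum\psi(s_i)=t-2$, we have $\prod\varepsilon_i=1$. The pairs $(X,Y)$ and $(\varepsilon_0\varepsilon_1W_1,\varepsilon_0\varepsilon_2W_2)$ have the same ordered spectra, and (4.1) is $\varepsilon_0\varepsilon_2$ times (2.1). So they are isomorphic if $s_2+s_3\ne2$. If $s_2+s_3=2$, then $s_0+s_1\ne2$ because $p$ is odd. In that case we compare the entries at the other extreme vector, using the symmetry $(03)(12)$ of both computations.

For the torus, $x_j=y_j=w(m-j)$. Since $N\gamma=\frac12-\alpha_2$, the entry (4.1) is $\mathsf C(1+\gamma)+\mathsf C(\gamma)=0$. So $(X,Y)\simeq(W_1,W_2)$.

In both cases, the monodromies at $0$ and $1$ act on the corresponding eigenvectors by $e^{2\pi\sqrt{-1}\,e_j}$, up to a common scalar. $\square$

### 4.2. A degree estimate

Evaluation of functions defines a holomorphic section $\sigma=\sum_jI_j(z)\,I_j^*$ of $\mathcal S^*$. As the $I_j$ are linearly independent, its projection to any non-zero flat direct summand is non-zero.

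**Proposition 4.3.** *In type (C) with $\ell\ge1$, the local system $V$ is irreducible, and $\sigma$ generically spans the line of depth $0$.*

*Proof.* Let $U$ be an irreducible summand as in (H1), and let $\sigma_U$ be the projection of $\sigma$. Let $\bar\sigma$ be its leading term in the graded bundle, and let $j\geq1$ be minimal with $\vartheta^j\bar\sigma=0$. We show that $j>\ell$. Then $\bar\sigma$ has depth $0$ and $U$ contains the line of depth $0$. As this holds for every $U$, the proposition follows.

The sections $\bar\sigma,\vartheta\bar\sigma,\dots,\vartheta^{j-1}\bar\sigma$ generate a $\vartheta$-stable subbundle of rank $j$ on $\overline{\mathcal M}$. Their wedge product is the image in the graded bundle of the Wronskian $\sigma_U\wedge\sigma_U'\wedge\dots\wedge\sigma_U^{(j-1)}$.

This Wronskian is holomorphic on $\mathcal M$. At each cusp, its order is at least the sum of the $j$ smallest powers in Proposition 4.1, corrected by $-\binom j2$ at $0$ and $1$, and by $+\binom j2$ at $\infty$. Let $D$ be the sum of these three lower bounds. By (H2), $D\le0$.

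At the $i$-th cusp, the $j$ smallest exponents have consecutive indices, say $k_i,\dots,k_i+j-1$. Put $M=N+1-j$ and $y=1-\alpha_0-(j-1)\gamma$, so that $0\le k_i\le M$. Summing the exponents and using $\sum\alpha_i+2(N-1)\gamma=2$, we find
$$\frac Dj=My+\sum_{i=1}^3k_i\big(\alpha_i-y+(k_i-1)\gamma\big).\tag{4.3}$$

Suppose that $j\le\ell$. Since $\ell\le\nu<N$, we have $M\ge2$ and $0<y<(M-1)\gamma$.

If $M\ge3$, each term of the sum with $k_i\ge1$ is greater than
$$-y\,\frac{k_i(M-k_i)}{M-1}\ \ge\ -\frac{My}3.$$
Hence $D>0$.

If $M=2$, then $\ell=N-1$, so $N\gamma<1$ and $\alpha_1+\alpha_2+\alpha_3=1+y-N\gamma>y$. The $i$-th term of the sum is at least $\min(0,\alpha_i-y)$, and these three minima add up to more than $-2y$. Again $D>0$.

In both cases we contradict (H2), so $j>\ell$. $\square$

## 5. Density for four-holed spheres and one-holed tori

### 5.1. From Hodge numbers to density

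**Lemma 5.1.** *Suppose that $V$ is of type (A), (B) or (C), with first Hodge number $1$. Then $V$ is irreducible. It is dense if $N=1$, or if it is not projectively isomorphic to its dual.*

*Proof.* In type (C), irreducibility is Proposition 4.3. In types (A) and (B), the depth and the local monodromy have simple joint spectrum at each cusp, by Lemma 3.4(1). A sub-VHS is then spanned by basis vectors at both $0$ and $1$. So it is stable under the Leonard pair, and irreducibility follows from (H1).

Pass to a finite Galois cover on which the monodromy has connected Zariski closure, and decompose as in (H1). Exactly one summand contains the line of depth $0$, and it is the smallest local system containing that line. It is therefore stable under the Galois group, so it is everything. Thus the semisimple part $\mathfrak g$ of the monodromy Lie algebra acts irreducibly. This settles the case $N=1$.

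By (H3), we have a grading $\mathfrak g=\bigoplus\mathfrak g^k$ by change of depth, with $\vartheta\in\mathfrak g^1$. No proper step of the Hodge filtration is flat. So, at a general point, $\vartheta$ is non-zero on every graded piece except the last.

The flat connection is the sum of $\vartheta$, its adjoint, and a connection that preserves the grading. It therefore preserves the subalgebra generated by $\mathfrak g^{-1}$, $\mathfrak g^0$ and $\mathfrak g^1$, which is consequently an ideal. The complementary ideal is semisimple with no part of degree $0$, so it vanishes. Hence these three spaces generate $\mathfrak g$.

Suppose that $\mathfrak l=[\mathfrak g^0,\mathfrak g^0]$ is non-zero. It acts trivially on all graded pieces of dimension one. In type (B), it is the $\mathfrak{sl}_2$ of the piece of dimension two. In type (C), the last piece is an irreducible $\mathfrak g^0$-module, so $[\mathfrak l,\vartheta]$ contains a non-zero map from the line of depth $\ell-1$ to the last piece. In both cases $\mathfrak g$ contains a nilpotent of rank one, and (L1) applies.

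Suppose that $\mathfrak l=0$. Then $\mathfrak g^0$ is a Cartan subalgebra and all simple roots have degree one. The grading is that of a principal $\mathfrak{sl}_2$, so the Hodge numbers are palindromic. In type (A), (L2) applies to $\vartheta$. The only other possibility is $(1,2,1)$, and every proper irreducible subalgebra of $\mathfrak{sl}_4$ is orthogonal or symplectic.

So either $\mathfrak g$ is the full special linear algebra, or it preserves a non-degenerate bilinear form. Such a form is unique up to a scalar, so the monodromy preserves it projectively. $\square$

### 5.2. Distinguishing four-holed spheres

The next result is used both to exclude self-duality and in the induction.

**Proposition 5.2.** *Let $V$ and $V'$ be spaces of the four-holed sphere, both of dimension $N+1\ge2$. Then $V$ is irreducible, and the following hold.*

1. *If $V'$ is projectively isomorphic to $V$, then $b_i'\equiv\pm b_i \pmod p$ for all $i$. In particular $\pi_i'=\pi_i$.*
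2. *If $V'$ is projectively isomorphic to $V^*$, then $N=1$, and so the conclusion of (1) holds.*

*Proof.* All statements are Galois invariant. For $N\le2$, each $T_i$ has distinct eigenvalues, so $V$ is irreducible. For $N=1$, the ratio of these eigenvalues is $q^{\pm2b_i}$, which gives the result.

**Case $N\ge3$.** Irreducibility is Lemma 5.1. Let $t$ be the smaller of the two critical values. One of the two VHS is not pure, so by (H1) neither is, and $t$ is critical for both.

For (1), we show that the exponents of $V$ and $V'$ agree up to translation at each cusp. In types (A) and (B), the isomorphism matches the basis lines, preserving the depth and, up to a common shift, the exponents modulo $1$. Lemma 3.4(1) then gives the claim. In type (C), Proposition 4.3 shows that the isomorphism takes $\sigma$ to a multiple of $\sigma'$. So the functions of $\mathcal S'$ are those of $\mathcal S$ multiplied by a common function, and the claim follows from Proposition 4.1. By Lemma 3.4(3) and the congruence $\beta\equiv-b_it/p \pmod 1$, we get $b_i'\equiv\pm b_i$.

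For (2), the Hodge numbers of $V'$ are those of $V$ in reverse order. So both are of type (A), or both are $(1,2,1)$. The same argument shows that $E'_k+E_{N-k}$ is independent of $k$. This contradicts Lemma 3.4(2), applied to both spaces.

**Case $N=2$.** Up to a scalar, $T_i$ has eigenvalues $q^{2-2b_i},1,q^{2+2b_i}$. If $\mu\in\mathbb Z/p$ is the power of $q$ on the middle line, then the sum of the three powers minus $3\mu$ is $4$. This condition does not depend on the scalar.

For (2), some element of $\{2b_i-2,\,0,\,-2b_i-2\}$ must satisfy this condition. That forces $3b_i\equiv\varepsilon_i=\pm1$ for each $i$, so $3\nmid p$. We get
$$6s_i\equiv\varepsilon_j+\varepsilon_k-\varepsilon_i-3,\qquad 6s_0\equiv-\varepsilon_1-\varepsilon_2-\varepsilon_3-3.$$
One of the four signed sums of the $\varepsilon_i$ is $\pm3$. So some $s_i$ is $0$ or $-1$ modulo $p$, which is impossible.

For (1), it suffices to show that the isomorphism $\phi$ preserves the middle line at each $\delta_i$. Suppose that it does not at $\delta_i$. The condition above gives $3(b_i\pm1)\equiv0$, so $3\mid p$ and $b_i\equiv\pm(p/3+\varepsilon_i)$ with $\varepsilon_i=\pm1$. Comparing eigenvalues, we find $b_i'\equiv\pm(p/3-\varepsilon_i)$. Moreover, $\phi$ preserves the two labels $p/3\pm1$, and it sends the label $p/3+3\varepsilon_i$ to the different label $p/3-3\varepsilon_i$.

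Suppose that $\phi$ preserves the middle line at another curve $\delta_k$. Then $\phi^{-1}W_i'\phi$ is a polynomial of degree at most two in $W_i$, and it is tridiagonal in the basis of $\delta_k$. Since $W_i^2$ is not tridiagonal there, the polynomial is affine. It fixes two eigenvalues, so $\phi^{-1}W'_i\phi=W_i$. This is false on the third line.

Hence $\phi$ preserves none of the three middle lines. The admissible triple $(p/3+\varepsilon_1-2,\ p/3+\varepsilon_2,\ p/3+\varepsilon_3)$ has even sum, and admissibility then requires this sum to exceed $p$. So $\sum\varepsilon_i>2$. For $V'$, the same argument gives $-\sum\varepsilon_i>2$, a contradiction. $\square$

### 5.3. Proof of Theorem 1.1 for these surfaces

**Tori with $c,N\ge1$.** We apply Lemma 5.1, so we may assume $N\geq2$. In type (C), the Hodge numbers are not palindromic, so $V$ is not self-dual. In type (A), self-duality would force $e_1-e_0\equiv e_N-e_{N-1}\pmod 1$. This reads $2\equiv2N\pmod p$, which is false. So $V$ is dense.

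**Spheres with $N\ge3$.** Lemma 5.1 and Proposition 5.2(2) give density.

**Spheres with $N=2$.** Here $p\ge7$, and each $T_i$ has projective order $p$. A proper closed irreducible subgroup of $\mathrm{PSU}_3$ is imprimitive, or conjugate to $\mathrm{SO}_3$, or finite with all elements of order at most $7$ (see [Bl] for the finite groups).

In the imprimitive case, $T_1$ or $T_2$ would permute three lines cyclically, and so would have order $3$. The group $\mathrm{SO}_3$ is excluded by Proposition 5.2(2). In the finite case $p=7$ and the $s_i$ are $2,1,1,1$. Then $t=2$ is critical and of type (A), so this conjugate is not unitary and the image is infinite. Hence $V$ is dense.

**Spheres with $N=1$.** The image is irreducible and generated by elements of odd order. If it is not dense, it is therefore $A_4$ or $A_5$, and each $T_i$ has order $3$ or $5$. Then $s_i=k_ip/15$, where the $k_i$ are positive integers with sum $15$, and each sum $k_i+k_j$ with $i\neq j$ is divisible by $3$ or $5$.

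The conjugate $t=2$ is unitary, so $\sum\alpha_i$ is odd, as in the proof of Lemma 3.2. Hence some $k_i$ is at least $8$. The other three have pairwise sums in $\{3,5,6\}$ and total at most $7$, so they are $1,2,4$.

Conversely, suppose that the $k_i$ are $1,2,4,8$. The units modulo $15$ are $\pm1,\pm2,\pm4,\pm8$, so $\sum\alpha_i$ is odd for every $t$, and all conjugates are unitary. The traces are algebraic integers, so the image is finite. It contains an element of order $5$, so it is $A_5$. By Lemma 2.1(2), these are exactly the colorings in case (b). $\square$

We call the quadruples of case (b) *icosahedral*. Each consists of four distinct labels. Note that every non-zero space of a four-holed sphere is primitive, being dense or icosahedral.

## 6. End of the proof of density

We argue by induction on the complexity $3g-3+n$, which we may now assume to be at least $2$. We also assume $\dim V\ge2$. Let $\mathfrak g\subset\mathfrak{sl}(V)$ be the semisimple part of the Lie algebra of the Zariski closure of the image. This closure is reductive, because a Galois conjugate is unitary.

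### 6.1. Connecting the basis vectors

For odd representatives $x$ and $a\ge3$, let $x\otimes a$ be the interval of odd $z$ such that $(x,a,z)$ is admissible. The following facts are immediate from the admissibility conditions.

* The interval $x\otimes a$ has at least two elements if $x\ne1$.
* The intervals $x\otimes a$ and $(x+2)\otimes a$ meet. Their lower ends differ, and their upper ends differ unless both are $p-2$.

So, for non-trivial labels, the set $R(a_1,\dots,a_k)$ of odd $z$ with $V(0;a_1,\dots,a_k,z)\ne0$ is an interval. It has at least two elements if $k\ge2$.

In genus $0$ we use a *comb*, that is, a path of internal edges with the punctures attached in some order. In genus $1$ we use a *necklace*, that is, a cycle with the punctures attached. Each internal edge lies inside a four-holed sphere, and we speak of the pieces *around* that edge.

**Lemma 6.1.** *For a comb or a necklace, any two admissible labelings are connected by changing one internal edge at a time. For a comb with $\dim V\ge2$, there is a piece of dimension at least $2$ around every internal edge.*

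*Proof.* For a comb, we use induction on $n$, allowing the first label $a_1$ to be trivial. The labelings with a given label $x$ on the first internal edge are connected, and the possible $x$ form an interval. For two consecutive values, the intervals $x\otimes a_3$, $(x+2)\otimes a_3$ and $R(a_4,\dots,a_n)$ meet pairwise. So they have a common point, which gives two labelings that differ only on the first edge.

Now suppose that two labelings differ only on one edge, by $x$ and $x+2$. Let $y$ be their label on an adjacent internal edge, and let $a$ be the puncture between the two edges. The union of $x\otimes a$ and $(x+2)\otimes a$ contains all neighbors $y\pm2$ that lie in $[1,p-2]$. The interval $R$ of the punctures beyond $y$ contains one of these neighbors. So the label of the adjacent edge is not constant, and by connectedness there is a piece of dimension at least $2$ around it. This propagates along the comb.

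For a necklace, take an edge whose reduced label $x$ is minimal, and suppose $x<m$. At each end of the edge, the other two labels have representatives $a\in[2,m]$ and $y\in[x,p-x]$ with $x+y+a$ odd. Thus $x$ is neither $y+a-1$ nor $2p-y-a-1$, and it can be replaced by $x+2$. This increases the reduced label. So every labeling is connected to the constant labeling $m$. $\square$

### 6.2. Two criteria

Let $\delta$ be a non-separating curve if $g\ge1$, and a curve enclosing two punctures if $g=0$. Write $V=\bigoplus_xV_x$ according to the label on $\delta$. Each $V_x$ is the space of a surface of lower complexity. By induction, it is dense or has finite projective image. We regard $\mathfrak{sl}(V_x)$ as acting by zero on the other summands.

**Lemma 6.2.** *Suppose that $V_x$ is dense, that $\dim V_x\ge2$, and that no other $V_{x'}$ is projectively isomorphic to $V_x$ or $V_x^*$. Then $\mathfrak{sl}(V_x)\subset\mathfrak g$.*

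*Proof.* The semisimple Lie algebra coming from the cut surface has a simple ideal $\mathfrak a$ that maps isomorphically onto $\mathfrak{sl}(V_x)$. If $\mathfrak a$ acts non-trivially on $V_{x'}$, then $V_{x'}$ is dense and $\mathfrak a\simeq\mathfrak{sl}(V_{x'})$. We get an equivariant isomorphism $\mathfrak{sl}(V_x)\simeq\mathfrak{sl}(V_{x'})$. Hence $V_{x'}$ is projectively isomorphic to $V_x$ or $V_x^*$, and $x'=x$. $\square$

**Lemma 6.3.** *Let $g\le1$. If $\mathfrak{sl}(V_x)\subset\mathfrak g$ for some $x$ with $\dim V_x\ge2$, then $V$ is dense.*

*Proof.* A nilpotent of rank one in $\mathfrak g$ acts non-trivially on exactly one irreducible summand $U$ of $V$. By (L1), it lies in a simple ideal $\mathfrak a$ which acts as $\mathfrak{sl}(U)$ or $\mathfrak{sp}(U)$ on $U$, and trivially on the other summands. In particular $V_x\subset U=\mathfrak aV$. The distinct translates of $U$ under the mapping class group are non-isomorphic irreducible $\mathfrak g$-modules, so their sum is direct.

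Choose a comb or necklace that contains $\delta$. If a piece around an edge meets $U$, its intersections with the translates of $U$ form a system of imprimitivity. The piece is primitive, so it lies in $U$. By Lemma 6.1, $U=V$.

It remains to exclude $\mathfrak g=\mathfrak{sp}(V)$ when $V\ne V_x$. In that case $T_\delta$ multiplies the symplectic form by a scalar $\mu$. The form is non-degenerate on $V_x=\mathfrak{sl}(V_x)V$, so $\mu=\theta_x^2$.

By Lemma 6.1, there is a piece around $\delta$, of dimension at least $2$, in which the label $x$ occurs. The form identifies its dual with a piece. By Proposition 5.2, both pieces have dimension $2$ and carry the same two labels $x,x'$ on $\delta$. So $\{\mu/\theta_x,\mu/\theta_{x'}\}=\{\theta_x,\theta_{x'}\}$. This gives $\theta_x^2=\theta_{x'}^2$, which is false in a piece of dimension $2$. $\square$

### 6.3. Genus zero

Here $n\ge5$. Choose a comb whose first four punctures have labels $a,b,c,d$, with $\delta$ enclosing the first two. By Lemma 6.1, there is a piece $V(0;x,c,d,e)$ of dimension at least $2$ around the second edge. In particular $x\ne1$ and $\dim V_x\ge2$.

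If $n\ge6$, then $V_x$ is dense by induction. If $n=5$, we can choose the order of the punctures so that this piece is not icosahedral. Otherwise, any three of the five labels would be distinct members of one of the two icosahedral quadruples. The five labels would then be distinct. A triple containing a label outside the first quadruple and a label outside the second would give a contradiction.

Suppose that $V_{x'}$ is projectively isomorphic to $V_x$ or to its dual. By Proposition 5.2, some piece $V(0;x',c,d,e')$ of $V_{x'}$ has the same constants $\pi_i$ as ours. With $u=w(x)-w(x')$ and $v=w(e)-w(e')$, this says
$$w(c)u+w(d)v=0,\qquad w(d)u+w(c)v=0,\qquad w(x)w(e)=w(x')w(e').$$
If $c\ne d$, we get $x'=x$. If $c=d$, we get $x'=x$ or $(x',e')=(e,x)$.

In the latter case, the label $x$ is compatible with the remaining punctures. So $V_x$ contains the piece $V(0;x,c,c,x)$, which has dimension at least $2$. Repeating the argument with this piece gives $x'=x$. Lemmas 6.2 and 6.3 now show that $V$ is dense.

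### 6.4. Genus one

Here $n\ge2$, and $V_x=V(0;x,x,a_1,\dots,a_n)$. Put $R=R(a_1,\dots,a_n)$. For reduced $x$,
$$\dim V_x=\sum_{z\le2x-1,\ z\text{ odd}}\dim V(0;z,a_1,\dots,a_n).\tag{6.1}$$
By Lemmas 6.2 and 6.3, it suffices to find a summand that satisfies the hypotheses of Lemma 6.2.

If $n=2$, take $V_m$. It has dimension $|R|\ge2$, and it is not icosahedral because it has a repeated label. One of the constants $\pi_i$ of $V_x$ is $w(x)^2+w(a_1)w(a_2)$, which determines $x$. So Proposition 5.2 gives the last hypothesis.

If $n\ge3$, then $R$ contains $y\otimes a_n$ and $(y+2)\otimes a_n$ for some $y$. Hence $|R|\ge3$ or $p-2\in R$. Indeed, for $y\ge3$ these are distinct intervals with at least two elements each. For $y=1$, the second one has three elements or contains $p-2$.

If $p-2\in R$, take $x=m$. Otherwise, let $2x-1$ be the second largest element of $R$. By (6.1), $V_x$ has dimension at least $2$, and no other summand has the same dimension. It has $n+2\ge5$ non-trivial labels, so it is dense by induction.

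### 6.5. Genus at least two

The analogue of (6.1) now has only positive terms. So the $V_x$ have strictly increasing dimensions. By induction and Lemma 6.2, $\mathfrak{sl}(V_x)\subset\mathfrak g$ for all $x\ge2$. Moreover, $V_1$ is dense of dimension at least $2$, so that $\mathfrak{sl}(V_1)\subset\mathfrak g$, unless $g=2$ and $n\le1$.

The same holds for the summands $V'_x$ attached to a second curve $\delta'$, chosen disjoint from $\delta$ and such that $\delta\cup\delta'$ is non-separating. Since $(m,m,z)$ is always admissible, $V_m$ meets every $V'_x$, and $V'_m$ meets every $V_x$.

If two coordinate subspaces of dimension at least $2$ meet, their special linear algebras generate that of their sum. Hence $\mathfrak g=\mathfrak{sl}(V)$, unless $g=2$ and $n\le1$. In those two cases, $\mathfrak g$ contains $\mathfrak{sl}(H)$, where $H$ is the coordinate complement of $V_1\cap V'_1$. For $n=1$, this intersection is zero, and we are done.

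For $n=0$, the intersection is the vacuum line. A semisimple subalgebra of $\mathfrak{sl}(V)$ that contains $\mathfrak{sl}(H)$ is $\mathfrak{sl}(H)$ or $\mathfrak{sl}(V)$. In the first case, the vacuum line would be invariant under the mapping class group.

However, the vacuum is an extreme eigenvector of the Leonard pair of a torus piece. It is therefore cyclic for $W_2$, and has a non-zero component on every eigenline of $W_2$. As $\theta_1\neq\theta_2$, it is not an eigenvector of $T_2$. So $\mathfrak g=\mathfrak{sl}(V)$, and the proof of Theorem 1.1 is complete. $\square$

## 7. Applications

We use strong approximation [We], following Masbaum and Reid [MR]. It concerns a finitely generated Zariski dense subgroup of an adjoint absolutely simple group over a number field. At almost every prime of the adjoint trace field, the reduction of this subgroup contains the image of the simply connected group.

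*Proof of Corollary 1.2.* By Theorem 1.1, it suffices to show that the adjoint trace field is $\mathbb Q(\zeta_p+\zeta_p^{-1})$. It is contained in this field by unitarity.

Suppose that a Galois automorphism fixes all adjoint traces. By density and Goursat's lemma, it takes $V$ to a representation projectively isomorphic to $V$ or $V^*$. Restrict to a one-holed torus. The piece with boundary label $p-4$ occurs, since $g\ge2$. Up to isomorphism, it is the only constituent of dimension $2$ with infinite projective image. On it, $T_1$ has eigenvalue ratio $q^{\pm1}$. So the automorphism takes $q$ to $q^{\pm1}$. $\square$

*Proof of Corollary 1.3.* Give every puncture the label $m$, and let $p\ge7$ run over the primes. The three groups have trivial center. By [DGS, Corollary 8.4 and Remark 8.3], each non-trivial element has non-trivial image for some $p$. It then survives modulo almost every prime of the adjoint trace field.

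The image is dense by Theorem 1.1, and perfect by [DGS, Lemma 4.9]. So almost all of its reductions are perfect groups lying between a non-abelian finite simple group and its group of inner-diagonal automorphisms. These reductions are therefore simple. $\square$
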